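\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage{enumitem}

\newtheorem{mth}{Theorem}
\newtheorem*{cor}{Corollary}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{remark}
\newtheorem*{defn}{Definition}
\newtheorem*{rems}{Remarks}
\newtheorem*{ex}{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Se}{\mathbb S}
\newcommand{\U}{\mathbb U}
\newcommand{\calH}{\mathcal H}
\newcommand{\bfK}{\mathbf K}
\newcommand{\1}{\mathbf 1}
\newcommand{\dbar}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fii}{\varphi}
\newcommand{\cfii}{\check\varphi}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\Pol}{\operatorname{Pol}}
\newcommand{\capa}{\operatorname{cap}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}

\title[Corners and cusps of a hard wall]{Scaling limits of random normal matrix processes at corners and cusps of a hard wall}
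\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the scaling limits of normal matrix ensembles at corners and cusps of a hard wall in the bulk of the droplet. The potential is of class $C^2$ and, apart from mild thickness conditions, the wall need only have a tangent sector at the point in question. Corners produce a new family of explicit determinantal point fields, outward cusps produce Bessel fields, and a transition occurs when the excluded angle passes through $\pi/2$. We also obtain strong asymptotics for the Bergman polynomials of a piecewise analytic domain, both at the corners and in the interior.
\end{abstract}

\maketitle

Ameur, Kang, Makarov and Wennman \cite{AKMW} began the general study of normal matrix ensembles near singular boundary points. Their work raises two questions: which point fields appear there, and which side condition singles out the correct limit? At some distance from a cusp they proposed translation invariance. In this paper we answer both questions for corners and cusps of a hard wall against which the gas is pressed. We zoom at the singular point itself, where there is no translation invariance.

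Let $\Sigma\subset\C$ be a closed set, whose boundary is the \emph{wall}, and let $Q$ be a real potential. The system $\{\zeta_j\}_1^n$ has the law
\begin{equation}\label{law}
\frac1{Z_n}\prod_{j<k}|\zeta_j-\zeta_k|^2\prod_{j=1}^ne^{-nQ(\zeta_j)}\1_\Sigma(\zeta_j)\,dA(\zeta_j).
\end{equation}
Two examples to keep in mind are the Ginibre ensemble conditioned to leave a polygon empty, and a gas enclosed in a polygon with $Q=0$.

The side condition turns out to be a growth bound in the forbidden region, given by the blow-up of the obstacle function. It determines a Hilbert space of entire functions, whose reproducing kernel is the scaling limit. When the charge on the wall dominates, we compute this kernel by means of the Mellin transform.

\subsection*{Notational conventions} As in \cite{AKMW}, $dA=dx\,dy/\pi$ and $\Delta=\partial\dbar$. The normalized area of a set $E$ is $A(E)$, open discs are written $D(p;r)$, and $\Pol(k)$ consists of the polynomials of degree at most $k$. A cocycle is a function $g(z)\overline{g(w)}$ with $g$ continuous and unimodular. Positive constants $c,C$ may change from line to line but never depend on $n$, which is tacitly large. We put $0^0=1$.

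\section{Introduction and main results}

\subsection{External potential and hard wall}
We assume that $Q\in C^2(\C)$ and, if $\Sigma$ is unbounded, that $\liminf_{\zeta\to\infty}Q(\zeta)/\log|\zeta|^2>1$. We assume that $\Sigma$ has finitely many components and that area is doubling on it:
\begin{equation}\label{doub}
0<A(\Sigma\cap D(\zeta;2r))\le C\,A(\Sigma\cap D(\zeta;r)),\qquad(\zeta\in\Sigma,\ 0<r\le1).
\end{equation}
This allows Lipschitz walls as well as cusps of power type. No component is a point, so there is $r_0>0$ such that $\Sigma$ meets every circle of radius at most $r_0$ centered on $\Sigma$.

The obstacle function $\check Q$ is the largest subharmonic function which is at most $Q$ on $\Sigma$ and at most $\log|\zeta|^2+O(1)$ at infinity. By \cite[Chapter I]{ST} it is continuous, and the equilibrium measure $\sigma=\Delta\check Q\,dA$ is a probability measure carried by the compact set
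$$S^*=\{\zeta\in\Sigma;\ \check Q(\zeta)=Q(\zeta)\}.$$
Throughout we write $v=\check Q-Q$.

\subsection{Singular points of the wall}
We study a point of $\partial\Sigma$, which we place at the origin. Put
$$\Se_\beta=\{0\}\cup\{-re^{i\theta};\ r>0,\ |\theta|\le\beta\pi/2\}.$$
We assume that $\Sigma$ has a \emph{tangent sector} of angle $\beta\pi$, $0\le\beta\le2$. This means that for every $\eps>0$,
\begin{equation}\label{tang}
\Se_{\beta-\eps}\subset\Sigma\subset\Se_{\beta+\eps}\qquad\text{in some neighbourhood of }0.
\end{equation}
The excluded angle is $\alpha\pi$, and the excluded sector is $\U$, where
$$\alpha=2-\beta,\qquad \U=\C\setminus\Se_\beta=\{|\arg z|<\alpha\pi/2\}.$$

We also assume that the wall is \emph{under pressure}: near $0$,
\begin{equation}\label{press}
v=0\ \text{ on }\Sigma\qquad\text{and}\qquad v>0\ \text{ off }\Sigma.
\end{equation}
This is automatic if $\Delta Q(0)>0$ and $0$ is interior to the droplet of $Q$ without a wall. Indeed, $\check Q$ dominates the obstacle function without a wall, so $v\ge0$ near $0$, and $v$ is strictly superharmonic off $\Sigma$. It is also automatic if $Q=0$ and $\Sigma$ is compact with connected complement, since $v$ is then twice the Green function.

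\begin{defn}
We are in the \emph{wall regime} if $\Delta Q(0)>0$ and $\alpha\ge1/2$, or if $Q=0$ near $0$ and $\alpha>0$. We are in the \emph{mixed regime} if $\Delta Q(0)>0$ and $\alpha<1/2$.
\end{defn}

\subsection{Earlier work}
Universality at a regular free boundary is due to Hedenmalm and Wennman \cite{HW}. A double point was analyzed for a particular potential by Kr\"uger, Lee and Yang \cite{KLY}.

At a smooth wall the relevant kernel is $\int_0^1te^{t(z+\bar w)}\,dt$, which first arose for truncated unitary matrices \cite{ZS}. It was obtained by Lubinsky \cite{Lu} for fixed weights, and in \cite{ACC,Se} for radially symmetric ensembles. Cronvall and Wennman \cite{CW} proved that it is universal for real-analytic potentials and real-analytic walls.

For walls with corners, Charlier and Lenells \cite{CL} found the rate of decay of the equilibrium measure, and Johansson and Viklund \cite{JV} found the logarithmic term of $\log Z_n$ when $Q=0$. We know of no earlier identification of the scaling limit at a corner, even for $Q=0$.

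\subsection{Rescaled ensembles}
Let $\bfK_n$ be the reproducing kernel of the space $e^{-nQ/2}\Pol(n-1)$ with the norm of $L^2(\Sigma,dA)$. It is a correlation kernel for \eqref{law}, and it is defined on all of $\C^2$. We rescale by $z_j=\zeta_j/r_n$, where
$$r_n=\begin{cases}\inf\{r;\ n\sigma(D(0;r))\ge1\}&\text{in the wall regime},\\ 1/\sqrt{n\Delta Q(0)}&\text{in the mixed regime},\end{cases}$$
and we put $K_n(z,w)=r_n^2\,\bfK_n(r_nz,r_nw)$.

\subsection{Special functions}
For $0\le\beta<2$ we put
$$\lambda=\alpha^\alpha\beta^\beta,\qquad T=\pi^\alpha/\lambda,\qquad h(z)=\1_\U(z)\re z^{1/\alpha}.$$
The central role is played by the entire function of order $1/\alpha$
\begin{equation}\label{Psi}
\Psi_\beta(z)=\sum_{k=0}^\infty\frac{\Gamma(1+\beta(k+1))}{k!\,(k+1)!}\,z^k.
\end{equation}
Note that $\Psi_1(z)=e^z$. We also use the Mittag-Leffler function $E_\alpha(z)=\sum_0^\infty z^k/\Gamma(1+\alpha k)$, which satisfies $|E_\alpha|\le Ce^h$, see \cite[Chapter 3]{GKMR}.

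\subsection{Limiting kernels at corners and cusps}

\begin{mth}\label{T1}
In the wall regime, with $0<\beta<2$, there are cocycles $c_n$ such that
\begin{equation}\label{Kb}
c_n(z,w)K_n(z,w)\to K_\beta(z,w):=\frac1\beta\int_0^T\Psi_\beta(tz)\,\Psi_\beta(t\bar w)\,t\,dt
\end{equation}
locally uniformly on $\C^2$. The rescaled systems converge in law to the determinantal point field on $\Se_\beta$ with kernel $K_\beta$.
\end{mth}

\begin{mth}\label{T2}
In the wall regime, with $\beta=0$, suppose that for some $\nu\ge1$
$$\lim_{r\to0}\frac{A(\Sigma\cap D(0;tr))}{A(\Sigma\cap D(0;r))}=t^{\nu+1},\qquad(t>0).$$
Then $\{-z_j\}_1^n$ converges in law to the determinantal point field on $(0,\infty)$ whose kernel with respect to $dx$ is the Bessel kernel
$$\int_0^{\pi^2/4}J_\nu(2\sqrt{tx})\,J_\nu(2\sqrt{ty})\,dt.$$
\end{mth}

\begin{mth}\label{T3}
In the mixed regime, consider the entire functions $f$ such that
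$$\|f\|^2=\int_{\Se_\beta}|f|^2e^{-|z|^2}dA<\infty$$
and such that $f(z)\exp(-z^2/(2\cos\alpha\pi))$ has at most polynomial growth in $\U$. They form a Hilbert space with a reproducing kernel $L$, and there are cocycles $c_n$ such that
$$c_n(z,w)K_n(z,w)\to L(z,w)\,e^{-|z|^2/2-|w|^2/2}$$
locally uniformly on $\C^2$.
\end{mth}

\begin{rems}
(i) In the bulk, the limit thus depends only on the angle, or on $\nu$ at an outward cusp. The cusps of a deltoid have $\nu=3/2$. An inward cusp ($\alpha=0$) is invisible, since Theorem \ref{T3} then gives the Ginibre kernel.

(ii) For $\beta=1$ we get $\int_0^\pi te^{t(z+\bar w)}dt$. This is the hard edge theorem of \cite{CW}, with analyticity of the wall replaced by the existence of a tangent at one point. It applies at almost every bulk point of a Lipschitz wall.

(iii) For a polygonal hole in the Ginibre ensemble, \cite{CL} gives $r_n\asymp n^{-\alpha}$ when $\alpha>1/2$ and $r_n\asymp(n\log n)^{-1/2}$ at a right angle.

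(iv) We have no closed formula for the kernel in Theorem \ref{T3} when $\alpha>0$. Moreover, \eqref{press} excludes walls placed exactly along the boundary of the droplet, so our results do not settle the conjectures in \cite{AKMW}.
\end{rems}

\subsection{Bergman polynomials}\label{berg}
Let $G$ be a bounded Jordan domain whose boundary $\Gamma$ consists of finitely many closed regular analytic arcs. Suppose they meet at points $p_j$ with interior angles $\beta_j\pi$, $0<\beta_j<2$, and define $\alpha_j,\lambda_j$ accordingly. Let $B_n(\zeta)=\kappa_n\zeta^n+\cdots$, $\kappa_n>0$, be the orthonormal polynomials in $L^2(G,dA)$.

Let $\Phi$ be the conformal map of the exterior $G^e$ onto $\{|w|>1\}$ with $\Phi(\zeta)\sim\zeta/\capa G$ at infinity, and let $\phi$ map $G$ conformally onto the unit disc. By Lehman's theorem \cite{Le} there are $\gamma_j\ne0$, $c_j>0$ and unimodular $\omega_j,\eta_j$ such that, as $\zeta\to p_j$,
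\begin{equation}\label{leh}
\frac{\Phi(\zeta)}{\omega_j}-1\sim(\gamma_j(\zeta-p_j))^{1/\alpha_j},\qquad 1-\frac{\phi(\zeta)}{\eta_j}\sim c_j(-\gamma_j(\zeta-p_j))^{1/\beta_j}.
\end{equation}
By the same theorem, these maps and their inverses continue analytically near the vertex to any finite sector of the logarithmic surface, where the expansions persist and may be differentiated.

Stylianopoulos \cite{St} proved that $B_{n-1}\sim\sqrt n\,\Phi^{n-1}\Phi'$ in $G^e$, and that $\kappa_{n-1}^2=n(\capa G)^{-2n}(1+O(1/n))$. Mi\~na-D\'iaz and Wennman \cite{MW} obtained asymptotics inside $G$ when $\phi$ is analytic across all corners. The next theorem treats the corners themselves, and the interior of a general domain.

\begin{mth}\label{T4}
The following relations hold as $n\to\infty$.
\begin{enumerate}[label=\rm(\roman*),leftmargin=0.35in]
\item Locally uniformly for $z\in\C$,
$$\frac{n^{1/2-\alpha_j}}{\gamma_j\,\omega_j^n}\,B_{n-1}\Big(p_j+\frac z{\gamma_jn^{\alpha_j}}\Big)\to\frac1{\lambda_j}\sqrt{\frac{\alpha_j}{\beta_j}}\;\Psi_{\beta_j}\Big(\frac z{\lambda_j}\Big).$$
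\item The leading coefficients satisfy
$$\kappa_{n-1}^2=\frac n{(\capa G)^{2n}}\Big(1+\frac1{6n}\sum_j\Big(\beta_j+\frac1{\beta_j}-2\Big)+o\Big(\frac1n\Big)\Big).$$
\item Locally uniformly for $\zeta\in G$,
$$B_{n-1}(\zeta)=\sum_jn^{1/2-2/\beta_j}\Big(C_j\,\omega_j^n\,\frac{\eta_j\,\phi'(\zeta)}{(\eta_j-\phi(\zeta))^2}+o(1)\Big),$$
where $C_j=\pi^{-1}c_j\sqrt{\alpha_j\beta_j}\,\lambda_j^{1/\beta_j}\,\Gamma(1+1/\beta_j)^2\sin(\pi/\beta_j)$.
\end{enumerate}
\end{mth}

For $Q=0$ and $\Sigma=\bar G$ we have $Z_n=n!\prod_{k<n}\kappa_k^{-2}$, so (ii) is a term by term form of the logarithmic asymptotics of \cite{JV}.

\begin{cor}
Suppose that the largest angle is attained at $J$ corners and is not of the form $\pi/m$ with $m$ an integer. Then each compact subset of $G$ contains at most $2J-2$ zeros of $B_n$ for large $n$, and the normalized zero counting measures of $B_n$ converge to the equilibrium measure of $\bar G$.
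\end{cor}

This applies to every polygon except rectangles, right triangles and equilateral triangles. Convergence was known along a subsequence \cite{LSS}, and along the full sequence when there is a re-entrant corner \cite{SS}.

\begin{ex}
For the regular hexagon with center $0$ and a vertex at $1$, direct computation gives $B_6(1)\approx4.61$, while (i) predicts $4.60$.
\end{ex}

\subsection{Plan of the paper}
In Section \ref{S2} we find the blow-up of the obstacle function. In Section \ref{S3} we show that it determines the limiting kernel, which proves Theorem \ref{T3}. In Section \ref{S4} we compute the kernels in Theorems \ref{T1} and \ref{T2}. Section \ref{S5} treats Bergman polynomials.

The normal families argument goes back to \cite{AKM}. Identifying a limit by two inequalities for an extremal problem, one of which comes from a Paley--Wiener embedding, is the strategy of \cite{CW}, with roots in the work of Lubinsky. Our proofs of both inequalities are different, since they cannot use smoothness of the wall. The Mellin structure of a corner appears, for the Grunsky matrix, in \cite{JV}.

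\section{The obstacle function near a singular point}\label{S2}

\subsection{A H\"older estimate}
We use Beurling's projection theorem \cite[Section 4.5]{R} in the following form. If a closed set meets all circles $|\zeta-w|=t$ with $0<t\le r$, then the harmonic measure of $|\zeta-w|=r$, seen from $\zeta\in D(w;r)$ in the complement of the set, is at most $\frac4\pi\arctan\sqrt{|\zeta-w|/r}$.

\begin{lem}\label{hold}
There is $\delta>0$ such that, if $w\in\Sigma$, $R\le r_0$ and $|\Delta Q|\le\Lambda$ on $D(w;R)$, then
$$v(\zeta)\le C\Big(\frac{|\zeta-w|}R\Big)^\delta\Big(\sup_{D(w;R)}v^++\Lambda R^2\Big),\qquad \zeta\in D(w;R).$$
\end{lem}

\begin{proof}
Let $m(r)=\sup_{D(w;r)}v^+$. In $D(w;r)$, the function $v+\Lambda(|\zeta-w|^2-r^2)$ is subharmonic, at most $m(r)$, and non-positive on $\Sigma$. Hence $m(r/2)\le\theta m(r)+\Lambda r^2$ with $\theta=\frac4\pi\arctan2^{-1/2}\in(\frac14,1)$. Now iterate.
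\end{proof}

\subsection{The blow-up}

\begin{prop}\label{blow}
As $r\to0$, the following limits hold locally uniformly on $\C$.
\begin{enumerate}[label=\rm(\roman*),leftmargin=0.35in]
\item In the wall regime, $v(rz)/v(r)\to h(z)$. If $\Delta Q(0)>0$, then also $v(r)/r^2\to\infty$.
\item In the mixed regime,
$$\frac{v(rz)}{\Delta Q(0)r^2}\to\1_\U(z)\Big(\frac{\re z^2}{\cos\alpha\pi}-|z|^2\Big).$$
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Lambda$ be the maximum of $|\Delta Q|$ over a small disc about $0$, so that $\Lambda=0$ if $Q=0$ near $0$. Put $m(r)=\sup_{D(0;r)}v$ and $N(r)=v(r)+\Lambda r^2$.

(i) If $E\subset\U$ is compact, then \eqref{tang} and Harnack's inequality give $v\le C_EN(r)$ on $rE$ for small $r$. In particular $N(2r)\le C_0N(r)$.

Given $\eps>0$, we have for small $r$ that $v\le C_\eps N(r)$ on the circle $|\zeta|=2r$, except on the arcs in $\Se_{\beta+2\eps}\setminus\Se_{\beta-\eps}$. These have angular measure $O(\eps)$. Since $v+\Lambda|\zeta|^2$ is subharmonic,
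$$m(r)\le C_\eps N(r)+C\eps\,m(2r),\qquad\text{so}\qquad\frac{m(r)}{N(r)}\le C_\eps+CC_0\eps\,\frac{m(2r)}{N(2r)}.$$
Fixing $\eps$ with $CC_0\eps<1/2$, we find $r_1>0$ such that
\begin{equation}\label{carl}
m(r)\le CN(r),\qquad N(2r)\le C_0N(r),\qquad(r\le r_1).
\end{equation}

The functions $V_r(z)=v(rz)/N(r)$ are thus locally bounded. Each point of $\Se_\beta$ is a limit of points of $r^{-1}\Sigma$; when $\beta=0$ this holds because $\Sigma$ meets all small circles about $0$. So on compact sets Lemma \ref{hold} gives
$$0\le V_r(z)\le C(\dist(z,\Se_\beta)+o(1))^\delta.$$
Together with interior gradient estimates in $\U$, this shows that each sequence $r\to0$ has a subsequence along which $V_r\to V$ locally uniformly and $\Delta Q(0)r^2/N(r)\to k$. Here $V\ge0$ is continuous, $V=0$ on $\Se_\beta$, and $\Delta V=-k$ in $\U$.

If $k>0$ then $\alpha\ge1/2$, and $V$ dominates a positive multiple of the Green potential of area measure in $\U$. This potential is infinite, since the Green function decays like $|w|^{-1/\alpha}$ in smaller sectors. Hence $k=0$, so $N(r)\sim v(r)$ and $V(1)=1$. A positive harmonic function in $\U$ which vanishes on $\partial\U$ is a multiple of $h$, so $V=h$.

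(ii) Fix $\alpha'$ with $\alpha<\alpha'<1/2$. The function $b=\re\zeta^2/\cos\alpha'\pi-|\zeta|^2$ has $\Delta b=-1$, and $b\ge c|\zeta|^2$ off $\Sigma$ near $0$. By the maximum principle $v\le Cb$ there. Hence $m(r)\le Cr^2$, and \eqref{carl} holds again. As above, $v(rz)/(\Delta Q(0)r^2)$ has locally uniform limits along subsequences. Such a limit differs from the asserted one by a function which vanishes on $\Se_\beta$, is harmonic in $\U$, and is $O(|z|^2)$. As $2\alpha<1$, this function is zero by the Phragm\'en--Lindel\"of principle.
\end{proof}

\subsection{The rescaled data}
Let $H_n(z)=n(Q(0)+2\partial Q(0)r_nz+\partial^2Q(0)r_n^2z^2)$ and
$$\fii_n(z)=nQ(r_nz)-\re H_n(z),\qquad v_n(z)=nv(r_nz),\qquad\cfii_n=\fii_n+v_n.$$
Then $\cfii_n$ is subharmonic, and $\cfii_n\le\fii_n$ on $\Sigma_n:=r_n^{-1}\Sigma$.

The measure $\Delta h\,dA$ gives mass $1/2\pi$ to the unit disc. In the wall regime, Proposition \ref{blow} therefore yields $\sigma(D(0;r))\sim v(r)/2\pi$, so $r_n\to0$ and $nv(r_n)\to2\pi$. It follows that $\fii_n\to\fii$ and $\cfii_n\to\cfii$ locally uniformly, where
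\begin{alignat*}{3}
\fii&=0,&\qquad\cfii&=2\pi h&\qquad&\text{in the wall regime},\\
\fii&=|z|^2,&\cfii&=\1_{\Se_\beta}|z|^2+\1_\U\frac{\re z^2}{\cos\alpha\pi}&&\text{in the mixed regime}.
\end{alignat*}

Put $d\mu_n=a_n\1_{\Sigma_n}dA$. When $\beta>0$ we take $a_n=1$, and then $\mu_n$ converges vaguely to $d\mu=\1_{\Se_\beta}dA$. When $\beta=0$ we assume the hypothesis of Theorem \ref{T2} and choose $a_n$ so that $\mu_n(D(0;1))=1/(\nu+1)$. Then $\mu_n$ converges vaguely to the measure $d\mu=|x|^\nu dx$ on the negative axis.

Fix $R_0$ with $S^*\subset D(0;R_0)$ and let $\Sigma_n'=\Sigma_n\cap D(0;R_0/r_n)$.

\begin{lem}\label{poly}
There is $d>0$ such that the following statements hold for $w\in\Sigma_n'$, with $\ell(w)=(2+|w|)^{-d}$.
\begin{enumerate}[label=\rm(\alph*),leftmargin=0.35in]
\item In $D(w;\ell(w))$ we have $v_n\le C$, and $\fii_n$ differs from a harmonic function by $O(1)$.
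\item $\mu_n(D(w;t))\ge c\,t^d(2+|w|)^{-d}$ for $0<t\le1$.
\item $\mu_n(\Sigma_n'\cap D(0;R))\le CR^d$ for $R\ge1$, and $d\mu_n\le C|z|^ddA$ off $\Sigma_n'$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $nN(r_n)=O(1)$, \eqref{carl} gives $nN(Rr_n)\le CR^{d_0}$ for $1\le R\le r_1/r_n$, with some exponent $d_0$. In particular $n\le Cr_n^{-d_0}$. Hence $v_n^++|\Delta\fii_n|\le C(2+|z|)^{d_0}$ for $|z|\le2R_0/r_n$. Lemma \ref{hold} with $R=r_n$ now gives (a) for any $d\ge d_0/\delta$. Parts (b) and (c) follow by iterating \eqref{doub}, because $\mu_n(D(0;1))\asymp1$ and because $A(\Sigma\cap D(\zeta;1))$ is bounded below for $\zeta$ in a compact part of $\Sigma$.
\end{proof}

\section{Limiting kernels: Proof of Theorem \ref{T3}}\label{S3}

Let $\calH_n=e^{-H_n/2}\Pol(n-1)$, with the norm $\|f\|_n^2=\int|f|^2e^{-\fii_n}d\mu_n$. Its reproducing kernel $L_n$ satisfies
\begin{equation}\label{gauge}
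c_n(z,w)K_n(z,w)=a_nL_n(z,w)e^{-\fii_n(z)/2-\fii_n(w)/2}
\end{equation}
for suitable cocycles $c_n$. For real $N$, let $\calH^N$ consist of the entire functions with
$$|f(z)|\le C_f(1+|z|)^{-N}e^{\cfii(z)/2},\qquad\|f\|^2:=\int|f|^2e^{-\fii}d\mu<\infty.$$
Let $\calH$ be the union of all the spaces $\calH^N$.

\subsection{An a priori estimate}

\begin{lem}\label{apr}
There is $K$ such that $|f(z)|^2\le C(2+|z|)^Ke^{\cfii_n(z)}\|f\|_n^2$ for all $f\in\calH_n$ and $z\in\C$.
\end{lem}

\begin{proof}
Let $\|f\|_n=1$ and $u=\log|f|^2-\cfii_n$. Then $u$ is upper semicontinuous, bounded above, and subharmonic off $S_n^*=r_n^{-1}S^*$. Put $K=d(d+1)$ and
$$b(z)=K\log(2+\min\{|z|,r_1/r_n\}).$$
By \eqref{press} we may assume that $S^*$ meets all circles $|\zeta|=r\le r_1$. By Beurling's estimate, harmonic measure in the complement of $S_n^*$ satisfies $\omega_z(\{|w|>t\})\le C(|z|/t)^{1/2}$ for $t\le r_1/r_n$. Hence $\int b\,d\omega_z\le b(z)+C$. If $w$ maximizes $u-b$ over $S_n^*$, we conclude that
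\begin{equation}\label{ub}
u(z)-b(z)\le u(w)-b(w)+C,\qquad(z\in\C).
\end{equation}

We have $v_n(w)=0$. So \eqref{ub} and Lemma \ref{poly}(a) show that $|f|^2e^{-\fii_n}=e^{u+v_n}$ is at most $C$ times its central value throughout $D(w;\ell(w))$. In this disc it is comparable to $|g|^2$ for a holomorphic $g$. By Cauchy's estimate there is a fixed $\eps>0$ such that $|f|^2e^{-\fii_n}\ge ce^{u(w)}$ in $D(w;\eps\ell(w))$. Lemma \ref{poly}(b) then gives
$$1=\|f\|_n^2\ge c\,e^{u(w)}(2+|w|)^{-K}\ge c\,e^{u(w)-b(w)}.$$
Inserting this in \eqref{ub} finishes the proof.
\end{proof}

\subsection{Approximation by weighted polynomials}

\begin{lem}\label{app}
There is $N_0$ such that, for each $f\in\calH^{N_0}$, there are $f_n\in e^{-H_n/2}\Pol(n-2)$ with $f_n\to f$ locally uniformly and $\|f_n\|_n\to\|f\|$.
\end{lem}

\begin{proof}
Fix $N$ with $2N\ge3d+1$ and put $N_0=N+4$. The measure $\Delta\cfii\,dA$ has infinite mass. We can therefore find positive measures $\varrho_n\le\Delta\cfii_n\,dA$ of mass $N+2$, supported in a fixed disc. The functions
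$$\psi_n(z)=\cfii_n(z)-\int\log|z-w|^2\,d\varrho_n(w)$$
are subharmonic, and
\begin{equation}\label{psin}
\psi_n=\cfii_n-(N+2)\log(1+|z|^2)+O(1)
\end{equation}
uniformly in $z$ and $n$. This is clear outside a large fixed disc. Inside that disc, the lower bound is trivial and the upper bound follows from the maximum principle.

Let $R_n\to\infty$ so slowly that $|\cfii_n-\cfii|\le1$ in $D(0;2R_n)$. Let $\chi_n$ be a smooth cutoff supported in this disc, equal to $1$ in $D(0;R_n)$, with $0\le\chi_n\le1$ and $|\dbar\chi_n|\le1$. By H\"ormander's theorem \cite[Theorem 4.4.2]{H}, the equation $\dbar u_n=f\dbar\chi_n$ has a solution with
$$\int|u_n|^2e^{-\psi_n}(1+|z|^2)^{-2}dA\le\int|f\dbar\chi_n|^2e^{-\psi_n}dA\le CR_n^{-2}.$$
The entire functions $f_n=\chi_nf-u_n$ thus converge to $f$ locally uniformly, and by \eqref{psin},
\begin{equation}\label{fn}
\int|f_n|^2(1+|z|^2)^Ne^{-\cfii_n}dA\le C.
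\end{equation}
Since $\check Q\le\log|\zeta|^2+O(1)$ at infinity, this forces $f_ne^{H_n/2}\in\Pol(n-2)$.

For $w\in\Sigma_n'$, Lemma \ref{poly}(a), the mean value inequality and \eqref{fn} give
$$|f_n(w)|^2e^{-\fii_n(w)}\le\frac C{\ell(w)^2}\int_{D(w;\ell(w))}|f_n|^2e^{-\cfii_n}dA\le C(2+|w|)^{-d-1}.$$
On $\Sigma_n\setminus\Sigma_n'$ we use \eqref{fn} directly, together with $\cfii_n\le\fii_n$. By Lemma \ref{poly}(c) we obtain $\int_{|z|>R}|f_n|^2e^{-\fii_n}d\mu_n\le C/R$. Vague convergence of $\mu_n$ now gives $\|f_n\|_n\to\|f\|$.
\end{proof}

\begin{lem}\label{dens}
For any $N$, each $f\in\calH$ is a limit, both pointwise and in norm, of functions in $\calH^N$.
\end{lem}

\begin{proof}
In the mixed regime $\cfii\ge|z|^2$ is homogeneous of degree $2$, so $f_t(z)=f(tz)$ is in $\calH^N$ for $0<t<1$. As $t\to1$,
$$\|f_t\|^2=t^{-2}\int|f|^2e^{-|z|^2/t^2}d\mu\to\|f\|^2.$$
Together with pointwise convergence, this gives convergence in norm.

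In the wall regime, Picard's theorem provides a constant $a$ such that $E_\alpha(\pi^\alpha z)-a$ has infinitely many zeros. Dividing by a polynomial we obtain, for any $N'\ge0$, an entire $g$ with $g(0)=1$ and $|g|\le C(1+|z|)^{-N'}e^{\pi h}$. If $N'$ is large, then $f((1-\eps)^\alpha z)\,g(\eps^\alpha z)$ is in $\calH^N$, since $h$ is homogeneous of degree $1/\alpha$. It tends to $f$ as $\eps\to0$, because $g$ is bounded on $\Se_\beta$ and dilations act continuously on $L^2(\mu)$.
\end{proof}

\subsection{Convergence of the kernels}

\begin{prop}\label{conv}
The space $\calH$ is a Hilbert space with a reproducing kernel $L$, and $L_n\to L$ locally uniformly on $\C^2$.
\end{prop}

\begin{proof}
Lemmas \ref{apr} and \ref{app} give $|f(z)|^2\le C(2+|z|)^Ke^{\cfii(z)}\|f\|^2$ for $f\in\calH^{N_0}$. By Lemma \ref{dens} this holds for all $f\in\calH$. Point evaluations are thus bounded, and $\calH$ is complete by Fatou's lemma.

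By Lemma \ref{apr}, the unit vectors $L_n(\cdot,z)/L_n(z,z)^{1/2}$ form a normal family. Its limits are in $\calH$ and have norm at most $1$. Hence $\limsup L_n(z,z)\le L(z,z)$.

On the other hand, Lemma \ref{app} gives $\liminf L_n(z,z)\ge|f(z)|^2/\|f\|^2$ for non-zero $f\in\calH^{N_0}$. By Lemma \ref{dens}, $\liminf L_n(z,z)\ge L(z,z)$.

The functions $L_n$ are locally bounded and entire in $(z,\bar w)$, so convergence on the diagonal implies locally uniform convergence.
\end{proof}

Theorem \ref{T3} follows from Proposition \ref{conv} and \eqref{gauge}. \qed

\smallskip

In all cases, the correlation measures of the rescaled systems converge vaguely to those defined by $Le^{-\fii(z)/2-\fii(w)/2}$ and $\mu$. By Hadamard's inequality the factorial moments grow at most geometrically, so the point processes converge in law.

\section{A Paley--Wiener theorem for sectors: Proof of Theorems \ref{T1} and \ref{T2}}\label{S4}

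We now compute $L$ in the wall regime. To treat corners and cusps together, we take $b\ge1$ and give $\calH$ the norm
\begin{equation}\label{norm}
\|f\|_*^2=\int_0^\infty\int_{-1/2}^{1/2}|f(-re^{i\beta\pi x})|^2\,dx\;r^{2b-1}dr.
\end{equation}
For a corner, $b=1$ and $\|f\|^2=\beta\|f\|_*^2$. For a cusp, $2b=\nu+1$ and $\|f\|=\|f\|_*$.

\subsection{Mellin transforms}
Write $\tilde f(s)=\int_0^\infty f(-r)r^{s-1}dr$. Let $f\in\calH^N$ with $N$ large. Rotating the ray of integration and applying Plancherel's theorem, we get
\begin{equation}\label{planch}
\|f\|_*^2=\frac1{2\pi}\int_\R|\tilde f(b+i\xi)|^2\,\frac{\sinh\beta\pi\xi}{\beta\pi\xi}\,d\xi,
\end{equation}
where the last quotient is $1$ if $\beta=0$. Define
$$c(u)=\frac{\Gamma(1+\beta(u+b))}{\Gamma(1+u)\,\Gamma(u+2b)},\qquad\Psi(z)=\sum_{k=0}^\infty c(k)z^k,$$
and
$$\Theta(s)=\frac{\pi\,c(-s)}{\sin\pi s}=\frac{\Gamma(s)\,\Gamma(1+\beta(b-s))}{\Gamma(2b-s)}.$$
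This choice has two properties. First,
\begin{equation}\label{mod}
|\Theta(b+i\xi)|^2=|\Gamma(1+i\beta\xi)|^2=\frac{\beta\pi\xi}{\sinh\beta\pi\xi}.
\end{equation}
Second, since $\alpha+\beta=2$, Stirling's formula gives a real $\vartheta$ such that
\begin{equation}\label{stir}
|c(u)\,\Gamma(1+\alpha u)|\asymp\lambda^{\re u}(1+|u|)^\vartheta
\end{equation}
for $\re u\ge0$, and also for $-b\le\re u\le0$, $|\im u|\ge1$.

\subsection{The Paley--Wiener theorem}

\begin{prop}\label{PW}
The formula
\begin{equation}\label{trans}
f(z)=\int_0^Tg(t)\,\Psi(tz)\,t^{2b-1}dt
\end{equation}
defines a unitary map of $L^2((0,T),t^{2b-1}dt)$ onto $(\calH,\|\cdot\|_*)$. On the line $\re s=b$ we have, in the $L^2$ sense,
\begin{equation}\label{ftil}
\tilde f(s)=\Theta(s)M(-s),\qquad M(u):=\int_0^Tg(t)\,t^{u+2b-1}dt.
\end{equation}
\end{prop}

\begin{proof}
\emph{Isometry.} Let $g\in C_c^\infty(0,T)$. Then $f(z)=\sum c(k)M(k)z^k$. For each $j$ we have $|M(u)|\le C_jT^{\re u}(1+|u|)^{-j}$ when $\re u\ge-b$. We claim that
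\begin{equation}\label{MB}
f(-w)=\frac1{2\pi i}\int_{\re s=b}\Theta(s)M(-s)w^{-s}ds,\qquad(|\arg w|\le\beta\pi/2).
\end{equation}
Recall that $|\Gamma(x+iy)|\ge\Gamma(x)e^{-\pi|y|/2}$ for $x\ge1/2$. On the line $\re s=-x$, where $x=k+\frac12$, \eqref{stir} therefore bounds the integrand by
$$\frac{C(\lambda T|w|)^x}{\Gamma(1+\alpha x)(1+|s|)^2};$$
the exponential factors in $\im s$ cancel since $\alpha+\beta=2$. Likewise the integrand tends to zero in vertical strips. So we may move the line to $-\infty$. The residue at $s=-k$ is $c(k)M(k)(-w)^k$, which proves \eqref{MB}.

By \eqref{MB}, $f$ is bounded on $\Se_\beta$ and satisfies \eqref{planch} and \eqref{ftil}. From \eqref{mod} we get
$$\|f\|_*^2=\frac1{2\pi}\int_\R|M(-b-i\xi)|^2d\xi=\int_0^T|g|^2t^{2b-1}dt.$$
By \eqref{stir} and $\lambda T=\pi^\alpha$, the Taylor series gives $\log|f(z)|\le(\pi+o(1))|z|^{1/\alpha}$. The Phragm\'en--Lindel\"of principle in $\U$ improves this to $|f|\le Ce^{\pi h}$, so $f\in\calH$. As $\calH$ is complete, \eqref{trans} is an isometry of the whole $L^2$-space into $\calH$, and \eqref{ftil} persists.

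\emph{Surjectivity.} By Lemma \ref{dens} it suffices to represent $f\in\calH^N$ with $N$ large. Put
$$I(u)=\frac1{2\pi i}\int f(z)\,z^{-u-1}dz,$$
where the contour is the boundary of $\U\setminus D(0;1)$, traversed from the lower ray to the upper one. Then $I$ is holomorphic for $\re u>-N$, and $I(k)$ is the $k$-th Taylor coefficient of $f$. Collapsing the contour onto the negative axis gives $I(-s)=\pi^{-1}\tilde f(s)\sin\pi s$ for $0<\re s<N$.

Now define $M=I/c$. Then $M(-s)=\tilde f(s)/\Theta(s)$ for $0<\re s\le b$. Since $\Theta$ has no zeros there, and $c$ has none for $\re u>-1$, the function $M$ is holomorphic for $\re u\ge-b$. It is square integrable on $\re u=-b$, by \eqref{planch} and \eqref{mod}.

In the strip $-b\le\re u\le0$ we have $|I(u)|\le Ce^{\alpha\pi|\im u|/2}$, so $M$ has polynomial growth there by \eqref{stir}. For $\re u\ge0$ we substitute $z=\zeta^\alpha$. The function $e^{-\pi\zeta}f(\zeta^\alpha)$ is $O((1+|\zeta|)^{-2})$ in the right half-plane, so it is the Laplace transform of a bounded function $g_0$ on $(0,\infty)$. By the convolution theorem,
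$$I(u)=\frac\alpha{2\pi i}\int_{\re\zeta=1}f(\zeta^\alpha)\zeta^{-\alpha u-1}d\zeta=\frac\alpha{\Gamma(1+\alpha u)}\int_0^\pi g_0(\pi-t)\,t^{\alpha u}dt.$$
In view of \eqref{stir}, $T^{-u}M(u)$ has polynomial growth in the whole half-plane $\re u\ge-b$. Having square integrable boundary values, it belongs to the Hardy space $H^2$.

By the classical Paley--Wiener theorem, $M$ has the form \eqref{ftil} for some $g\in L^2((0,T),t^{2b-1}dt)$. Since $I(k)=c(k)M(k)$, the two sides of \eqref{trans} have the same Taylor coefficients.
\end{proof}

\subsection{Proof of Theorems \ref{T1} and \ref{T2}}
By Proposition \ref{PW}, the reproducing kernel for the norm \eqref{norm} is
$$\int_0^T\Psi(tz)\Psi(t\bar w)\,t^{2b-1}dt.$$
For a corner we have $\Psi=\Psi_\beta$, so $L=K_\beta$. For a cusp we have $T=\pi^2/4$ and $\Psi(-x)=x^{-\nu/2}J_\nu(2\sqrt x)$, and passing from $x^\nu dx$ to $dx$ gives the kernel in Theorem \ref{T2}. Both theorems now follow from Proposition \ref{conv}. \qed

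\section{Bergman polynomials: Proof of Theorem \ref{T4}}\label{S5}

We take $Q=0$ and $\Sigma=\bar G$. Norms and inner products are those of $L^2(dA)$ over the indicated set. When working at one corner we drop the index $j$ and use the \emph{chart} $z=\gamma n^\alpha(\zeta-p)$. By \eqref{leh}, $G$ converges to $\Se_\beta$ in the chart, and $\omega^{-n}\Phi^n\to\exp z^{1/\alpha}$ in $\U$. Dirichlet integrals are the same in the variables $\zeta$ and $z$.

\subsection{Faber polynomials}
The Faber polynomial $F_n$ is defined by $F_n=\Phi^n+e_n$ in $G^e$, with $e_n(\infty)=0$. Estimates like the following appear in \cite{St}.

\begin{lem}\label{fab}
In each chart, $\omega^{-n}F_n\to\alpha E_\alpha$ locally uniformly, and the $z$-derivative of $\omega^{-n}e_n$, extended by zero to $G$, converges in $L^2_{\rm loc}(\C)$ to $\1_\U e'$, where
$$e(z)=\alpha E_\alpha(z)-\exp z^{1/\alpha}.$$
For $R\ge1$, the integral of $|e_n'|^2$ over $G^e\setminus\bigcup_jD(p_j;Rn^{-\alpha_j})$ is at most $CR^{-2}+o(1)$. Moreover, for $0<\re s<1$,
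\begin{equation}\label{emel}
\int_0^\infty e(x)x^{s-1}dx=\alpha\Gamma(\alpha s)\rho(s),\qquad\rho(s):=\frac{\sin(\alpha-1)\pi s}{\sin\pi s}.
\end{equation}
\end{lem}

\begin{proof}
The Cauchy integral $\frac1{2\pi i}\int_\Gamma\Phi^n(t)(t-\zeta)^{-1}dt$ equals $F_n$ in $G$ and $e_n$ in $G^e$. Push each arc slightly into $G$, so that it leaves its endpoints along segments making a small angle with $\Gamma$. Away from the corners, $\Phi^n$ is then exponentially small. On the segments, in chart variables, we have $|\Phi^n|\le\exp(-c|t|^{1/\alpha})$, and $|t-z|\ge c(|t|+|z|)$ for exterior points $z$.

The contribution of these segments to $de_n/dz$ is therefore $O(|z|^{-2})$. After an integration by parts it is also $O(|z|^{-2/3})$ for $|z|\le1$, since $\int_0^\infty e^{-cx}(x^\alpha+|z|)^{-1}dx\le C|z|^{-2/3}$. This gives the tail estimate. By dominated convergence it also gives the convergence in $L^2_{\rm loc}$, with
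$$e(z)=\frac1{2\pi i}\int\frac{\exp t^{1/\alpha}}{t-z}\,dt,$$
the integral being taken over two rays $\arg t=\pm(\alpha\pi/2+\eps)$.

This is Hankel's integral for the Mittag-Leffler function \cite[Chapter 3]{GKMR}. It equals $\alpha E_\alpha(z)-\exp z^{1/\alpha}$ to the right of the contour and $\alpha E_\alpha(z)$ to the left. The assertion on $F_n$ follows by letting the contour pass through $G^e$ along an arc of $|t|=R$. Finally, \eqref{emel} follows from Fubini's theorem and the formula $\int_0^\infty x^{s-1}(x-t)^{-1}dx=\pi(-t)^{s-1}/\sin\pi s$.
\end{proof}

\subsection{A boundary relation}
Let $P_n=F_n+q_n$, where $q_n\in\Pol(n-1)$ is chosen so that $P_n'\perp\Pol(n-2)$ in $L^2(G)$. Then $B_{n-1}=P_n'/\|P_n'\|_G$. The area theorem and Pythagoras' theorem give, as in \cite{St},
\begin{equation}\label{area}
\frac{n^2}{\kappa_{n-1}^2(\capa G)^{2n}}=\|P_n'\|_G^2=n-\|e_n'\|_{G^e}^2-\|q_n'\|_G^2.
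\end{equation}

By Lemma \ref{fab}, $\|e_n'\|_{G^e}=O(1)$. As $\Gamma$ is Lipschitz, we can extend $e_n$ to a Sobolev function on $\C$ with bounded Dirichlet integral. For $f\in\Pol(n-2)$ we have $\int_\Gamma f\Phi^{-n}d\zeta=0$, and $\overline{F_n-e_n}=\Phi^{-n}$ on $\Gamma$. Green's formula thus gives $\langle f,F_n'\rangle_G=\langle f,\partial e_n\rangle_G$, so
\begin{equation}\label{orth}
\partial e_n+q_n'\perp\Pol(n-2)\quad\text{in }L^2(G).
\end{equation}
In particular $\|q_n'\|_G=O(1)$. Let $\tilde q_n$ be an extension of $q_n|_G$ to $\C$ with bounded Dirichlet integral, and put
$$y_n(\zeta)=\int_G\frac{\overline{\partial e_n(t)+q_n'(t)}}{\zeta-t}\,dA(t),\qquad u_n=\overline{e_n+\tilde q_n}-y_n.$$
These functions have bounded Dirichlet integrals on $\C$, since the Beurling transform is an isometry. The function $u_n$ is holomorphic in $G$. The function $y_n$ is holomorphic in $G^e$, and it is $O(\zeta^{-n})$ at infinity by \eqref{orth}. Hence
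\begin{equation}\label{yn}
y_n=\sum_{k\ge n}d_{n,k}\Phi^{-k}\ \text{ in }G^e,\qquad\sum_kk|d_{n,k}|^2\le C,
\end{equation}
and
\begin{equation}\label{RH}
\overline{P_n}=\Phi^{-n}+y_n+u_n\quad\text{on }\Gamma.
\end{equation}
Up to sign, $y_n|_{G^e}$ and $u_n|_G$ are Cauchy integrals of the H\"older continuous function $\overline{P_n}-\Phi^{-n}$. They are therefore continuous up to $\Gamma$.

\subsection{Wiener--Hopf factorization at a corner}
Fix a corner. Along a subsequence, $\omega^{-n}e_n$, $\omega^{-n}\tilde q_n$, $\omega^ny_n$ and $\omega^nu_n$ converge in the chart, weakly in the Dirichlet norm, to functions $e,q,y,u$ with
\begin{equation}\label{lim}
\bar e+\bar q=y+u\qquad\text{modulo constants}.
\end{equation}
Here $e,y$ are holomorphic in $\U$, and $q,u$ are holomorphic in the interior of $\Se_\beta$.

If $f$ is one of these four functions, let $\hat f(s)$, $s\in i\R$, denote the Mellin transform of $-r\partial_rf$ along the bisector of its sector. On the ray making an angle $\theta$ with the bisector, the corresponding transform is $e^{-i\theta s}\hat f(s)$. This remains true on the boundary rays, because finiteness of the Dirichlet integral makes $r\partial_rf$ continuous in $\theta$, as a tempered distribution in $\log r$. We describe three of the transforms. Below, $H^2$ is the Hardy space of the right half-plane.

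First, \eqref{emel} gives $\hat e(s)=\Gamma(1+\alpha s)\rho(s)$.

Next, let $m_n(t)=n\,\omega^{n-k}d_{n,k}$ for $k\le nt<k+1$. By \eqref{yn} these functions are bounded in $L^2((1,\infty),t\,dt)$, so we may assume that they converge weakly to some $m$. Then $y(z)=\int_1^\infty m(t)\exp(-tz^{1/\alpha})\,dt$ in $\U$, whence
$$\hat y(s)=\Gamma(1+\alpha s)Y(s),\qquad Y(s):=\int_1^\infty m(t)\,t^{-\alpha s}dt\in H^2.$$

To describe $\hat q$ we introduce
$$W(s)=\sqrt{\alpha\beta}\;\frac{\lambda^s\,\Gamma(1+s)^2}{\Gamma(1+\alpha s)\,\Gamma(1+\beta s)}.$$
This function has no zeros or poles for $\re s\ge0$. By the reflection formula and Stirling's formula,
\begin{gather}
W(s)W(-s)=\frac{\sin\alpha\pi s\,\sin\beta\pi s}{\sin^2\pi s}=1-\rho(s)^2,\label{W1}\\
W(s)=1-\frac1{12s}\Big(\frac1\alpha+\frac1\beta-2\Big)+O(s^{-2}),\qquad(\re s\ge0,\ s\to\infty).\label{W2}
\end{gather}
The chart differs from the scaling in Section \ref{S3} by a factor tending to $\pi^\alpha$. By Lemma \ref{apr}, the $z$-derivatives of $\omega^{-n}q_n$ thus converge locally uniformly to an entire continuation of $q'$, and $|q'|\le C(2+|z|)^Ke^h$. By Proposition \ref{PW}, after a dilation,
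$$q'(z)=\int_0^{1/\lambda}g(t)\Psi_\beta(tz)\,t\,dt,\qquad g\in L^2(t\,dt).$$
Since $\hat q(s)=\widetilde{q'}(1+s)$, formula \eqref{ftil} can be written
$$\hat q(s)=\Gamma(1+\alpha s)\frac{\sin\alpha\pi s}{\sin\pi s}X(-s),\qquad X(s):=\frac{\sqrt{\beta/\alpha}}{W(s)}\int_0^{1/\lambda}g(t)(\lambda t)^sdt\in H^2.$$
Comparing Taylor coefficients, we also see that
\begin{equation}\label{qX}
q'(z)=\sum_{k\ge1}\frac{\alpha k\,X(k)}{\Gamma(1+\alpha k)}z^{k-1}.
\end{equation}

Write $f^*(s)=\overline{f(\bar s)}$. On the rays $\arg z=\pm\alpha\pi/2$, the relation \eqref{lim} reads
$$\hat e\,e^{\pm i\alpha\pi s/2}+\hat q^*e^{\mp i\beta\pi s/2}=\hat y\,e^{\mp i\alpha\pi s/2}+\hat u\,e^{\pm i\beta\pi s/2}.$$
Eliminating $\hat u$ gives $\hat y\sin\pi s=\hat q^*\sin\beta\pi s-\hat e\sin(\alpha-1)\pi s$. This says that $1+Y(s)=(1-\rho(s)^2)(1+X^*(-s))$, and by \eqref{W1} it becomes
$$\frac{1+Y(s)}{W(s)}-1=W(-s)(1+X^*(-s))-1,\qquad(s\in i\R).$$
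By \eqref{W2}, the two sides belong to the Hardy spaces of opposite half-planes, so both vanish. Thus
\begin{equation}\label{sol}
1+Y=W,\qquad1+X=1/W.
\end{equation}
In particular, $m$ and $q'$ do not depend on the subsequence.

By Lemma \ref{fab}, \eqref{qX} and \eqref{sol}, the $z$-derivative of $\omega^{-n}P_n$ converges locally uniformly to
$$\sum_{k\ge1}\frac{\alpha k\,z^{k-1}}{\Gamma(1+\alpha k)W(k)}=\frac1\lambda\sqrt{\frac\alpha\beta}\;\Psi_\beta\Big(\frac z\lambda\Big).$$
Since $\|P_n'\|_G^2=n+O(1)$, this proves part (i).

\subsection{The leading coefficient}
By Lemma \ref{fab}, $\|e_n'\|^2_{G^e}\to\sum_j\|e'\|^2_\U$, where each term refers to the corner $p_j$.

Any two functions with finite Dirichlet integral satisfy $\langle\partial f_1,\partial f_2\rangle_\C=\langle\dbar f_1,\dbar f_2\rangle_\C$. The right hand side vanishes for the pairs $(\tilde q_n,e_n)$ and $(q,e)$. Using \eqref{orth} and Lemma \ref{fab} we get, along a subsequence of any given sequence,
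$$\|q_n'\|_G^2=-\langle q_n',\partial e_n\rangle_G=\langle\partial\tilde q_n,e_n'\rangle_{G^e}\to\sum_j\langle\partial q,e'\rangle_\U=-\sum_j\langle q',\partial e\rangle_{\Se_\beta}.$$
We may test \eqref{orth} against the polynomials of Lemma \ref{app}, which converge strongly in $L^2$. By Lemma \ref{dens} it follows that $\partial e+q'\perp q'$ in $L^2(\Se_\beta)$. Hence $\|q_n'\|_G^2\to\sum_j\|q'\|^2_{\Se_\beta}$.

We have $|\Gamma(1+i\alpha\xi)|^2=\alpha\pi\xi/\sinh\alpha\pi\xi$. Plancherel's theorem, \eqref{W1} and \eqref{sol} therefore give
$$\|e'\|_\U^2=\frac\alpha{2\pi}\int_\R(1-|W(i\xi)|^2)\,d\xi,\qquad\|q'\|_{\Se_\beta}^2=\frac\alpha{2\pi}\int_\R|1-W(i\xi)|^2d\xi.$$
By \eqref{W2} and Cauchy's theorem, their sum is
$$\frac\alpha\pi\int_\R\re(1-W(i\xi))\,d\xi=\frac\alpha{12}\Big(\frac1\alpha+\frac1\beta-2\Big)=\frac16\Big(\beta+\frac1\beta-2\Big).$$
Inserting this in \eqref{area} proves part (ii).

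\subsection{The interior}
We use an integral representation of the kind introduced for analytic boundaries in \cite{MD}. Put $\psi=\phi\circ\Phi^{-1}$ on the unit circle and
$$\Xi_n(w)=w^n+\sum_{k\ge n}\overline{d_{n,k}}\,w^k,\qquad|w|\le1.$$
By \eqref{RH}, $P_n=\Xi_n\circ\Phi+\bar u_n$ on $\Gamma$. Apply Cauchy's formula for the derivative in the variable $\phi$. The term $\bar u_n$ does not contribute, so
$$P_n'(\zeta)=\frac{\phi'(\zeta)}{2\pi i}\int_{|w|=1}\frac{\Xi_n(w)\,d\psi(w)}{(\psi(w)-\phi(\zeta))^2}.$$

Let $\zeta$ stay in a compact subset of $G$, and fix a small $\eps>0$. Continuing $\psi$ analytically, we replace each arc between consecutive points $\omega_j$ by two radial segments and an arc of $|w|=e^{-\eps}$. By \eqref{yn} and the Cauchy--Schwarz inequality,
\begin{equation}\label{dom}
|\Xi_n(w)|\le Ce^{-x/2}(1+|\log x|)^{1/2},\qquad|w|=e^{-x/n}.
\end{equation}
The circular arcs thus contribute exponentially small terms.

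Each segment $w=\omega e^{-x}$, $0<x<\eps$, is traversed twice. It is traversed inwards with the branch $\psi_+$ continued from the arc following $\omega$, and outwards with the branch $\psi_-$ continued from the preceding arc. By \eqref{leh}, as $x\to0$,
$$\psi_\pm\to\eta,\qquad d\psi_\pm=(1+o(1))\,\eta\,c\,e^{\pm i\pi/\beta}\,d(x^{\alpha/\beta}),$$
where $c=c_j$. Moreover $m$ is real by \eqref{sol}, so
$$\omega^{-n}\Xi_n(\omega e^{-x/n})\to e^{-x}+\int_1^\infty m(t)e^{-tx}dt.$$
The integral of this limit over $(0,\infty)$ against $d(x^{\alpha/\beta})$ is
$$\Gamma(1+\alpha/\beta)\,W(1/\beta)=\sqrt{\alpha\beta}\,\lambda^{1/\beta}\,\Gamma(1+1/\beta)^2.$$
By \eqref{dom} and dominated convergence, the corner $p_j$ therefore contributes
$$n^{-\alpha_j/\beta_j}\Big(C_j\,\omega_j^n\frac{\eta_j\phi'(\zeta)}{(\eta_j-\phi(\zeta))^2}+o(1)\Big)$$
to $P_n'(\zeta)$. Dividing by $\|P_n'\|_G\sim\sqrt n$ gives part (iii). The proof of Theorem \ref{T4} is complete. \qed

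\subsection{Proof of the corollary}
Let $\beta\pi$ be the largest angle. By (iii), the functions $n^{2/\beta-1/2}B_{n-1}$ form a normal family in $G$. Each limit is $\phi'$ times a rational function of $\phi$ which has $J$ double poles and vanishes at least twice at infinity. It therefore has at most $2J-2$ zeros, and Hurwitz's theorem gives the first assertion.

It also follows that $n^{-1}\log|B_{n-1}|\to0$ in $L^1_{\rm loc}(G)$. By Lemma \ref{apr}, $|B_{n-1}|\le n^C$ on $\bar G$. The subharmonic function $n^{-1}\log|B_{n-1}/\Phi^{n-1}|$ is hence at most $o(1)$ in $G^e$, and by (ii) its value at infinity tends to $0$. We conclude that $n^{-1}\log|B_{n-1}|\to\1_{G^e}\log|\Phi|$ in $L^1_{\rm loc}(\C)$. Taking Laplacians gives the second assertion. \qed

\begin{thebibliography}{99}

\bibitem{ACC} Y. Ameur, C. Charlier, J. Cronvall, \emph{Random normal matrices: eigenvalue correlations near a hard wall}, arXiv:2306.14166.

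\bibitem{AKM} Y. Ameur, N.-G. Kang, N. Makarov, \emph{Rescaling Ward identities in the random normal matrix model}, Constr. Approx. \textbf{50} (2019).

\bibitem{AKMW} Y. Ameur, N.-G. Kang, N. Makarov, A. Wennman, \emph{Scaling limits of random normal matrix processes at singular boundary points}, J. Funct. Anal. \textbf{278} (2020); arXiv:1510.08723.

\bibitem{CL} C. Charlier, J. Lenells, \emph{Balayage of measures: behavior near a corner}, arXiv:2403.02964.

\bibitem{CW} J. Cronvall, A. Wennman, \emph{A direct approach to soft and hard edge universality for random normal matrices}, arXiv:2511.18628.

\bibitem{GKMR} R. Gorenflo, A. Kilbas, F. Mainardi, S. Rogosin, \emph{Mittag-Leffler functions, related topics and applications}, Springer, 2014.

\bibitem{HW} H. Hedenmalm, A. Wennman, \emph{Planar orthogonal polynomials and boundary universality in the random normal matrix model}, Acta Math. \textbf{227} (2021).

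\bibitem{H} L. H\"ormander, \emph{An introduction to complex analysis in several variables}, 3rd ed., North-Holland, 1990.

\bibitem{JV} K. Johansson, F. Viklund, \emph{Coulomb gas and the Grunsky operator on a Jordan domain with corners}, arXiv:2309.00308.

\bibitem{KLY} T. Kr\"uger, S.-Y. Lee, M. Yang, \emph{Local statistics in normal matrix models with merging singularity}, Comm. Math. Phys. \textbf{406} (2025).

\bibitem{Le} R. S. Lehman, \emph{Development of the mapping function at an analytic corner}, Pacific J. Math. \textbf{7} (1957).

\bibitem{LSS} A. L. Levin, E. B. Saff, N. Stylianopoulos, \emph{Zero distribution of Bergman orthogonal polynomials for certain planar domains}, Constr. Approx. \textbf{19} (2003).

\bibitem{Lu} D. S. Lubinsky, \emph{Universality type limits for Bergman orthogonal polynomials}, Comput. Methods Funct. Theory \textbf{10} (2010).

\bibitem{MD} E. Mi\~na-D\'iaz, \emph{An asymptotic integral representation for Carleman orthogonal polynomials}, Int. Math. Res. Not. (2008).

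\bibitem{MW} E. Mi\~na-D\'iaz, A. Wennman, \emph{Asymptotics of Bergman polynomials for domains with reflection-invariant corners}, preprint, 2024.

\bibitem{R} T. Ransford, \emph{Potential theory in the complex plane}, Cambridge University Press, 1995.

\bibitem{SS} E. B. Saff, N. Stylianopoulos, \emph{On the zeros of asymptotically extremal polynomial sequences in the plane}, J. Approx. Theory \textbf{191} (2015).

\bibitem{ST} E. B. Saff, V. Totik, \emph{Logarithmic potentials with external fields}, Springer, 1997.

\bibitem{Se} S.-M. Seo, \emph{Edge behavior of two-dimensional Coulomb gases near a hard wall}, arXiv:2010.08818.

\bibitem{St} N. Stylianopoulos, \emph{Strong asymptotics for Bergman polynomials over domains with corners and applications}, Constr. Approx. \textbf{38} (2013).

\bibitem{ZS} K. \.Zyczkowski, H.-J. Sommers, \emph{Truncations of random unitary matrices}, J. Phys. A \textbf{33} (2000).

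\end{thebibliography}

\end{document}
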